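# Baxter equation and spectrum of deformed spin chains at irrational anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The joint spectrum of the conserved charges is determined for homogeneous chains with trigonometrically or elliptically deformed $s\ell_2$ symmetry, realized by unitary Weyl pairs with $q$ not a root of unity. The lattice sine-Gordon model of even length is included. The spectrum is the set on which the two Lyapunov exponents of the Baxter equation coincide, and the density of states is its Monge–Ampère equilibrium measure. For three or more sites the spectrum has Lebesgue measure zero at every irrational anisotropy. This extends the zero-measure property of the Hofstadter spectrum to arbitrarily many degrees of freedom.

**Contents.** 1 Introduction. 2 Transfer matrix on the quantum torus. 3 Baxter equation at rational anisotropy. 4 Spectrum from Lyapunov exponents. 5 Measure of the spectrum. 6 Summary. Appendices.

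## 1 Introduction

This paper concerns the spectrum of periodic chains whose sites carry infinite-dimensional representations of the trigonometric or elliptic deformation of $s\ell_2$. Chicherin, Derkachov, Karakhanyan and Kirschner [1] expressed the Baxter operators of these chains through one Heisenberg pair per site. Their construction is algebraic and leaves the Hilbert space and the spectrum open. We take the anisotropy $\eta$ real and the Weyl pairs unitary, so that the conserved charges are bounded self-adjoint operators. The trigonometric case then contains the lattice sine-Gordon model [2] with compact fields.

For rational $\eta$ the problem is finite-dimensional, and its trigonometric version is well understood. The functional relations go back to [3, 4, 5]. The spectrum depends only on the integrals of a classical background [6, 7], and completeness for the sine-Gordon chain is proved in [8]. Faddeev and Kashaev [9] identified a three-site chain with the Hofstadter problem and asked about the limit of large denominators.

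For irrational $\eta$ there is no finite-dimensional reduction, and the infinite products used in [1] diverge. The results known to us concern one degree of freedom. The spectrum of the critical Harper operator has measure zero [10, 11]; see [12] for dimension bounds and extended Harper operators. This spectrum is characterized by a complexified Lyapunov exponent [13], and its density of states is an equilibrium measure [14].

We prove the corresponding statements for chains of any length, treating both deformations in parallel. The Baxter equation is read as a quasi-periodic cocycle. The algebraic input is the Baxter equation for the explicit function obtained in [1] from the action of the $\mathrm Q$-operator.

The zero-measure statement needs a different method from those of [10, 11, 12], which rest on the structure of one-dimensional Jacobi operators. We show that isospectral motion along classical Liouville tori excludes ballistic transport, and that without ballistic transport the density of states is singular.

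Section 2 defines the model and states the results. Section 3 treats rational $\eta$. The two theorems are proved in Sections 4 and 5. The reduction of the $\mathrm L$-operators and two estimates are placed in the Appendices.

## 2 Transfer matrix on the quantum torus

### 2.1 Elliptic deformation case

Let $\tau\in i\mathbb R_+$ and $p=e^{\pi i\tau}$. We normalize the theta functions as

$$\vartheta_1(x)=(e^{\pi ix}-e^{-\pi ix})\prod_{k\ge1}(1-p^{2k}e^{\pm2\pi ix}),\qquad \vartheta_4(x)=\prod_{k\ge1}(1-p^{2k-1}e^{\pm2\pi ix}),$$

and write $[x]=\vartheta_1(x)$. Inside a factor, $\pm$ means the product over both signs. For $N\geq2$ sites of spin $\ell$ the transfer matrix is, up to a constant (Appendix A),

$$\mathrm t(u)=\sum_{\epsilon\in\{\pm1\}^N}\prod_{n=1}^N\frac{[\epsilon_nz_n+\epsilon_{n+1}z_{n+1}+a]\,[\epsilon_nz_n-\epsilon_{n+1}z_{n+1}+u]}{[2\epsilon_nz_n]}\;e^{\eta\,\epsilon\cdot\partial},\qquad a=-2\eta\ell .\tag{2.1}$$

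Site indices are cyclic, and the operators $\mathrm t(u)$ commute [15]. We call $n$ a *wall* of $\epsilon$ if $\epsilon_{n+1}=-\epsilon_n$. The number of walls is even.

Put $z_n=x_n+\tau/4$, $a=\eta+s$ and $\Lambda=\prod_n\vartheta_4(2x_n)$. We use $[x+\epsilon\tau/2]=-\epsilon p^{-1/2}e^{-\epsilon\pi ix}\vartheta_4(x)$ and conjugate by $\Lambda^{-1/2}\exp(\pi ia\sum x_n/\eta)$. Then (2.1) becomes

$$\mathrm T(u)=\Lambda^{-1/2}\sum_\epsilon e^{\eta\epsilon\cdot\partial/2}\,\Phi_\epsilon\,e^{\eta\epsilon\cdot\partial/2}\,\Lambda^{-1/2},\qquad \Phi_\epsilon=\prod_n\varphi_n .\tag{2.2}$$

If $n$ is not a wall,

$$\varphi_n=\vartheta_1\big(\epsilon_n(x_n-x_{n+1})+u\big)\,\vartheta_4\big(\epsilon_n(x_n+x_{n+1})+s\big).$$

At a wall, $u$ and $s$ are interchanged. Throughout we take $x_n$ real and assume

$$\eta\in\mathbb R,\qquad \operatorname{Re}s\in\{0,\tfrac12\},\qquad 0<\nu:=\operatorname{Im}s<\tfrac12\operatorname{Im}\tau .\tag{2.3}$$

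For $\operatorname{Re}s=0$ the spin lies on the line $-\frac12+i\mathbb R$. When $\eta$ varies, $s$ is kept fixed.

Since $\overline{\Phi_\epsilon(u)}=\Phi_{-\epsilon}(-\bar u)$, we have $\mathrm T(u)^*=\mathrm T(-\bar u)$. Together with quasi-periodicity in $u$ this gives

$$\mathrm T(u)=\sum_{m\equiv N\ (2)}H_m\,e^{\pi imu},\qquad H_m^*=H_m,\qquad H_{m+2N}=(-1)^Np^{m+N}H_m .\tag{2.4}$$

There are $g=N$ independent charges $H_m$, labelled by $m\in\mathcal M=\{-N+2,-N+4,\dots,N\}$. They are functions of the unitaries $Z_n=e^{2\pi ix_n}$ and $K_n=e^{\eta\partial_n}$, which obey $K_nZ_n=qZ_nK_n$ with $q=e^{2\pi i\eta}$.

### 2.2 Trigonometric deformation case

At $p=0$ formula (2.2) is the transfer matrix of the trigonometric $\mathrm L$-operator of [1], and (2.3) allows any $\nu>0$. For even $N$ and $\operatorname{Re}s=\frac12$ it is the homogeneous sine-Gordon chain (Appendix A).

Now $H_m=0$ for $|m|>N$, and $H_N=(-1)^NH_{-N}=K+K^{-1}$. The operator $K=K_1\cdots K_N$ commutes with all charges. We fix a sector $K=\kappa$ with $|\kappa|=1$. There remain $g=N-1$ charges, labelled by $\mathcal M=\{-N+2,\dots,N-2\}$, and $g$ Weyl pairs $(Z_n/Z_N,\,K_n)$, $n<N$.

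### 2.3 Statement of the results

In both cases $H=(H_m)_{m\in\mathcal M}$ lies in the quantum torus $\mathcal A_\eta$. This is the $C^*$-algebra generated by Weyl-ordered monomials $U_{\mathbf n}$, $\mathbf n\in\mathbb Z^{2g}$, with

$$U_{\mathbf n}U_{\mathbf n'}=e^{\pi i\eta\,\omega(\mathbf n,\mathbf n')}U_{\mathbf n+\mathbf n'},\qquad \operatorname{tr}U_{\mathbf n}=\delta_{\mathbf n,0},$$

where $\omega$ is the standard symplectic form. The trace is faithful. We write $\|a\|_2^2=\operatorname{tr}a^*a$ and identify the completion in this norm with $\ell^2(\mathbb Z^{2g})$.

Let $\Sigma\subset\mathbb R^g$ be the joint spectrum of $H$. The density of states $\mu$ is defined by $\int f\,d\mu=\operatorname{tr}f(H)$, and its support is $\Sigma$. For irrational $\eta$ the algebra is simple, so $\Sigma$ is the joint spectrum in every representation.

To $E\in\mathbb C^g$ we attach the function $E(u)$ obtained from (2.4) by replacing $H_m$ with $E_m$, $m\in\mathcal M$. The Baxter equation and its matrix are

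$$E(u)Q(u)=Q(u+2\eta)+\Delta(u)Q(u-2\eta),\qquad \mathrm A(u)=\begin{pmatrix}E(u)&-\Delta(u)\\1&0\end{pmatrix},\tag{2.5}$$

with $\Delta(u)=[u-\eta\pm s]^N$. Put $\mathrm A_k(u)=\mathrm A(u+2(k-1)\eta)\cdots\mathrm A(u)$.

The lines $\operatorname{Im}u=\nu$ and $\operatorname{Im}u=-\nu$ pass through zeros of $\Delta$. On them the top Lyapunov exponents are

$$L_\pm(E)=\lim_{k\to\infty}\frac1{2k}\int_0^2\log\|\mathrm A_k(x\pm i\nu)\|\,dx .$$

On each line the sum of the two exponents is the mean of $\log|\Delta|$, which is $2\pi N\nu$ by Jensen's formula. Hence

$$G(E)=\max(L_+,L_-)-\pi N\nu\ \ge 0,\tag{2.6}$$

and $G(E)=0$ means that the two exponents coincide on both lines.

For compact $S\subset\mathbb C^g$ let $V_S$ be the Siciak extremal function. It is the supremum of the plurisubharmonic functions that are $\le0$ on $S$ and $\le\log^+|E|+O(1)$ on $\mathbb C^g$. We put $dd^c=\frac i\pi\partial\bar\partial$.

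**Theorem 1.** *Let $\eta$ be irrational and $N\ge2$. In both cases of deformation $G$ is continuous, and*

$$\Sigma=\{E\in\mathbb C^g:\ G(E)=0\},\qquad G=V_\Sigma,\qquad \mu=(dd^cG)^g .$$

**Theorem 2.** *Let $\eta$ be irrational and $N\ge3$. In both cases of deformation $\Sigma$ has Lebesgue measure zero in $\mathbb R^g$. The measure $\mu$ is singular and gives no mass to any algebraic hypersurface.*

No Diophantine condition is imposed. In the trigonometric case the statements hold in every sector $\kappa$.

## 3 Baxter equation at rational anisotropy

### 3.1 Baxter equation

Let $\Gamma$ be a solution of $\Gamma(x+2\eta)=[x]\Gamma(x)$. We need it only on generic cosets of $2\eta\mathbb Z$, where it is defined by recursion, so $\eta$ may be real. For generic $\lambda\in\mathbb C^N$ put

$$\Psi_u(z)=\prod_n\Gamma(A\pm z_n\pm\lambda_n)\,\Gamma(B\pm z_n\pm\lambda_{n+1}),\qquad A=\eta+\tfrac{u-a}2,\quad B=\eta-\tfrac{u+a}2 .$$

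Up to conventions this is the function of [1, Section 4.5]. It satisfies

$$\mathrm t(u)\Psi_u=[u+a]^N\Psi_{u+2\eta}+[u-a]^N\Psi_{u-2\eta}.\tag{3.1}$$

We verify (3.1) in our conventions by Baxter's triangularization [16]. The bracket $\langle x|y\rangle=[x+y][x-y]$ is the determinant of two vectors $|x\rangle,|y\rangle\in\mathbb C^2$ that are even in their arguments. Put $b=(a+u)/2$ and $c=(a-u)/2$. Divide $\mathrm t(u)\Psi_u$ by the product defining $\Psi_u$, taken with $A-\eta$ and $B-\eta$ in place of $A$ and $B$. The result is $\operatorname{Tr}\mathbb L_1\cdots\mathbb L_N$, where

$$\mathbb L_n=\sum_{x\in\{z_n,-z_n\}}|x+c\rangle\,\frac{\langle x-c|\lambda_n\rangle\langle x-b|\lambda_{n+1}\rangle}{[2x]}\,\langle x+b| .$$

The identity $|x\rangle\langle y|z\rangle+|y\rangle\langle z|x\rangle+|z\rangle\langle x|y\rangle=0$ gives

$$\mathbb L_n|\lambda_{n+1}\rangle=[u-a]\,[-b\pm z_n\pm\lambda_{n+1}]\,|\lambda_n\rangle,\qquad \langle\lambda_n|\mathbb L_n=[u+a]\,[-c\pm z_n\pm\lambda_n]\,\langle\lambda_{n+1}| .$$

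Since $\langle\lambda_1|\lambda_1\rangle=0$, the product $\mathbb L_1\cdots\mathbb L_N$ is triangular. Its two diagonal entries yield the two terms of (3.1).

### 3.2 Chambers relation

For the rest of Section 3 the anisotropy is a nonzero reduced fraction $\beta$ with odd denominator $P$. The $P$-th powers of the generators are central in $\mathcal A_\beta$. Its irreducible representations $\pi_\chi$ have dimension $P^g$ and are labelled by the phases $\chi\in\mathbb R^{2g}/2\pi\mathbb Z^{2g}$ of these powers. We may take $\pi_\chi(U_{\mathbf n})=e^{i\chi\cdot\mathbf n/P}\pi_0(U_{\mathbf n})$.

**Lemma 1.** *With $\mathrm T(u)$ substituted for $E(u)$,*

$$\operatorname{Tr}\mathrm A_P(u)=\tilde\Lambda^{-1}\sum_\epsilon\tilde\Phi_\epsilon\prod_nK_n^{P\epsilon_n},\tag{3.2}$$

*where the tilde denotes the substitution $(x,u,s,p)\to(Px,Pu,Ps,p^P)$. The right hand side is central.*

For $p=0$ this is the known relation of [3, 4, 5]. We derive both cases from (3.1).

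*Proof.* It suffices to treat $p>0$ and to work with $\mathrm t(u)$. The product $[x]_P=\prod_{j=0}^{P-1}[x+2j\beta]$ equals $\vartheta_1(Px)$ with nome $p^P$. It is $2\beta$-periodic.

The coefficients of (3.1) are periodic under $u\to u+2P\beta$. The Cayley–Hamilton theorem for $\mathrm A_P$, whose entries commute, therefore gives

$$\operatorname{Tr}\mathrm A_P(u)\,\Psi_u=[u+a]_P^N\,\Psi_{u+2P\beta}+[u-a]_P^N\,\Psi_{u-2P\beta}.\tag{3.3}$$

Let $\mathrm t_P(u)$ be (2.1) with $[\,\cdot\,]_P$ in place of $[\,\cdot\,]$ and with step $P\beta$. We have $\Gamma(x+2P\beta)=[x]_P\Gamma(x)$. Hence (3.1) applies to $\mathrm t_P$, with the same $\Psi_u$ and with $a+2(P-1)\beta$ in place of $a$. This shows that $\mathrm t_P(u)\Psi_u$ also equals the right hand side of (3.3).

So $\operatorname{Tr}\mathrm A_P-\mathrm t_P$ annihilates $\Psi_u$ for all generic $\lambda$. This operator contains only the shifts $z_n\to z_n+(2k_n-P)\beta$ with $0\le k_n\le P$. Up to a common factor, the shifted functions are

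$$R_k(\lambda)=\prod_n\ \prod_{j=0}^{k_n-1}r_{n,j}(z_n)\prod_{j=0}^{P-k_n-1}r_{n,j}(-z_n),$$

$$r_{n,j}(x)=[A'+x+2j\beta\pm\lambda_n]\,[B'+x+2j\beta\pm\lambda_{n+1}],$$

where $A'=A-P\beta$ and $B'=B-P\beta$.

Given $l\in\{0,\dots,P\}^N$, set $\lambda_n=A'+z_n+2l_n\beta$ if $l_n<P$, and leave $\lambda_n$ generic if $l_n=P$. At this point $R_k=0$ unless $k\le l$ componentwise, while $R_l\ne0$ for generic $z$ and $u$. Thus the $R_k$ are linearly independent, and $\operatorname{Tr}\mathrm A_P=\mathrm t_P$.

The conjugation leading to (2.2) turns this into (3.2). The signs caused by the integer shift $P\beta$ cancel because walls come in pairs. ∎

For any $E\in\mathbb C^g$ the trace $\operatorname{Tr}\mathrm A_P(u)$ is $2\beta$-periodic by cyclicity. The multipliers of $E(u)$ and $\Delta(u)$ under $u\to u+1$ and $u\to u+\tau$ then show that it equals $f(Pu)$, where $f(U)=\sum f_me^{\pi imU}$ obeys the coefficient relation in (2.4) with nome $p^P$. In the trigonometric case $f_N=(-1)^Nf_{-N}=\kappa^P+\kappa^{-P}$. We normalize

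$$\hat f_m=e^{\pi iPs(N-|m|)}f_m\quad(|m|\le N),\qquad F(E)=(\hat f_m)_{m\in\mathcal M}.$$

The polynomial map $F:\mathbb C^g\to\mathbb C^g$ has degree $P$. Its top homogeneous part consists of the coefficients of $\prod_jE(u+2j\beta)$, with $E_{\pm N}$ set to zero in the trigonometric case. This part vanishes only at $E=0$. Therefore $F$ is proper, and each fibre has $P^g$ points counted with multiplicity.

Lemma 1 now takes the form of a Chambers relation [17],

$$F(\pi_\chi H)=w^P(\chi),\tag{3.4}$$

where $w^P(\chi)\in\mathbb R^g$ collects the normalized coefficients of the right hand side of (3.2).

### 3.3 Limit of large denominators

Introduce the commutative Laurent polynomials

$$w_m=\sum_\epsilon K^\epsilon\prod_{\text{walls }n}Z_n^{-\epsilon_n}\quad(m\ge0),\qquad w_m=(-1)^N\sum_\epsilon K^\epsilon\prod_{\text{walls }n}Z_{n+1}^{\epsilon_n}\quad(m<0).\tag{3.5}$$

Here $K^\epsilon=\prod K_n^{\epsilon_n}$, and $\epsilon$ runs over the configurations with exactly $N-|m|$ walls. Evaluating (3.5) on the central values $Z_n^P,K_n^P$ defines a map $w(\chi)$. In the trigonometric case we pass to a subsequence on which $\kappa^P$ converges, and use its limit in $w$.

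We claim that $w^P\to w$ as $P\to\infty$, together with all derivatives. By (2.3), $p^Pe^{2\pi P\nu}\to0$. On the lines $\operatorname{Im}U=\mp P\nu$ every $\vartheta_4$ in (3.2) therefore tends to $1$. Every $\vartheta_1$ is asymptotic to a single exponential of modulus $e^{\pi P\nu}$. Both statements hold uniformly for $\chi$ in a complex strip. We take the $m$-th Fourier coefficient on the lower line for $m\ge0$ and on the upper line for $m<0$. With $\sum_n(\epsilon_nx_n-\epsilon_{n+1}x_{n+1})=0$ this gives (3.5).

The same computation applied to (2.2) shows that

$$e^{\pi is(N-|m|)}H_m\ \longrightarrow\ \text{Weyl-ordered }w_m\qquad(p=0,\ \nu\to\infty).\tag{3.6}$$

**Lemma 2.** *The $w_m$, $m\in\mathcal M$, Poisson commute, and $dw$ has rank $g$ on a dense open set. For $N\ge3$ their Fourier modes span a space of dimension larger than $g$.*

*Proof.* By (3.6) the Weyl-ordered $w_m$ commute for every $\eta$. The first order in $\eta$ gives Poisson commutativity.

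Next let the variables be complex, with $|Z_n|=R^{(-1)^n(N+1-n)}$ and $R\to\infty$. Take $|K_n|=R^{1/4N}$ in the elliptic case and $|K_n|=1$ in the trigonometric one. Then $w_{\pm(N-2j)}$ is dominated, up to sign, by the single monomial

$$M_j^\pm=\prod_{n=1}^{2j}(Z_n/K_n)^{(-1)^n}\cdot(K_{2j+1}\cdots K_N)^{\pm1}.\tag{3.7}$$

The ratios $M_j^+/M_j^-=(K_{2j+1}\cdots K_N)^2$ for $0<j<N/2$, and $M_0^+=K$ in the elliptic case, contain no $Z_n$. The $M_j^+$ with $j\geq1$ have independent $Z$-parts. So the $g$ leading exponent vectors are linearly independent, and they remain independent modulo every odd prime. In particular some $g\times g$ Jacobian minor of $w$ is not identically zero.

The $Z$-parts of the leading exponents span $\lfloor N/2\rfloor$ dimensions. Those occurring in $w_{N-2}$ span $N-1$ dimensions, which is more if $N\geq 3$. ∎

### 3.4 Completeness

**Lemma 3.** *The joint eigenvalues of $\pi_\chi H$, with multiplicities, are exactly the solutions of $F(E)=w^P(\chi)$.*

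*Proof.* The claim is the identity

$$\det(X-\xi\cdot\pi_\chi H)=\prod_{F(E)=w^P(\chi)}(X-\xi\cdot E),\qquad X\in\mathbb C,\ \xi\in\mathbb C^g .$$

Both sides are meromorphic in complex $s$ and $\chi$, and in the elliptic case also in $p$, $|p|<1$. In that case $K$ remains a variable at $p=0$. It suffices to prove the identity on an open set. By (3.4), it is enough to find one parameter point with $P^g$ distinct joint eigenvalues.

Take $p=0$, then $\nu$ large, then $\chi$ deep in the complex region used for (3.7). After rescaling, the matrices $\pi_\chi H_m$ are arbitrarily close to the Weyl monomials (3.7), which must therefore commute. Their exponents are independent modulo $P$, so every nontrivial product of their powers with exponents in $\{0,\dots,P-1\}$ is traceless. Hence each of the $P^g$ possible joint eigenvalues occurs exactly once. ∎

## 4 Spectrum from Lyapunov exponents

We use the following published results.

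1. The Lyapunov exponents of an analytic one-frequency matrix cocycle, possibly singular, are jointly continuous in the frequency and the cocycle at every irrational frequency [18, Theorem 1.5].
2. $V_S=\sup(\deg f)^{-1}\log|f|$, taken over polynomials with $|f|\le1$ on $S$. For a degree $P$ map whose top homogeneous part vanishes only at $0$, one has $V_{F^{-1}(S)}=P^{-1}V_S\circ F$ [19, Chapter 5].
3. On continuous plurisubharmonic functions, $(dd^c\,\cdot)^g$ is continuous under locally uniform convergence and gives no mass to pluripolar sets. If $V_S$ is continuous, then $(dd^cV_S)^g$ is a probability measure supported in $S$ [19, Chapters 3–5].
4. The norm in $\mathcal A_\eta$ of a fixed finite sum $\sum a_{\mathbf n}U_{\mathbf n}$ is continuous in $\eta$ [20].

Fix an irrational $\eta$. Consecutive continued fraction denominators are coprime. So there are infinitely many $\beta$ with odd denominator $P$ and $|\eta-\beta|\le P^{-2}$. Objects at anisotropy $\beta$ carry the label $\beta$.

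We first show that, uniformly in $E\in\mathbb C^g$,

$$G_\beta(E)=P^{-1}\big(\log^+|F(E)|+O(1)\big),\qquad |F|=\max_m|F_m| .\tag{4.1}$$

Let $f(Pu)=\operatorname{Tr}\mathrm A_P(u)$ and $|\hat f|=\max_{|m|\le N}|\hat f_m|$. Consider $f/(e^{\pi NP\nu}|\hat f|)$ on the two lines $\operatorname{Im}U=\pm P\nu$. Its harmonics with $|m|\le N$ have modulus at most $1$, and on one of the lines one of them has modulus $1$. The other harmonics sum to $o(1)$ in a strip around each line, because $p^Pe^{2\pi P\nu}\to0$.

The mean of the logarithm of the modulus is continuous on nonzero holomorphic functions. By compactness, the supremum of $\log|f|$ over both lines and the larger of its two means are both $\pi NP\nu+\log|\hat f|+O(1)$. Likewise, the supremum and the mean of $\frac12\log|\det\mathrm A_P|$ on either line are $\pi NP\nu+O(1)$.

Now $PL_\pm$ is the mean logarithm of the spectral radius of $\mathrm A_P$. This radius is comparable to $\max(|\operatorname{Tr}\mathrm A_P|,|\det\mathrm A_P|^{1/2})$, and (4.1) follows.

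By Lemma 3, $\Sigma_\beta=F^{-1}(S_P)$ with $S_P=w^P(\mathbb R^{2g})$. By Lemma 2, for large $P$ the set $S_P$ contains a fixed real ball and lies in a fixed ball. Thus $V_{S_P}=\log^+|\cdot|+O(1)$. Results 1 and 2 and formula (4.1) give

$$V_{\Sigma_\beta}=G_\beta+O(1/P)\ \longrightarrow\ G\quad\text{locally uniformly}.\tag{4.2}$$

In particular $G$ is continuous and plurisubharmonic. By its definition, $G\le\log^+|E|+C$.

The moments of $\mu_\beta$ converge to those of $\mu$. So every point of $\Sigma=\operatorname{supp}\mu$ is a limit of points of $\Sigma_\beta$. By (4.2), $G=0$ on $\Sigma$, and hence $G\le V_\Sigma$.

Conversely, for a polynomial $f$ we have

$$|f(E)|\le\|f(H^\beta)\|\,\exp\big(\deg f\cdot V_{\Sigma_\beta}(E)\big).$$

By result 4 the norm tends to $\max_\Sigma|f|$, so $V_\Sigma\le G$. Therefore $G=V_\Sigma$. A compact subset of $\mathbb R^g$ is polynomially convex, so the zero set of $G$ is $\Sigma$.

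It remains to identify $\mu$. The Monge–Ampère measure of $P^{-1}\log^+|F|$ is $P^{-g}$ times the pullback of Haar measure on the torus $\{|w_m|=1\}$. These measures have uniformly bounded supports, since $V_{\Sigma_\beta}\ge\log|E|-C$. They converge weakly to $(dd^cG)^g$.

For a polynomial $f$ of degree less than $P$, the sum $P^{-g}\sum_{F(E)=w}f(E)$ is entire in $w$ and of sublinear growth. It is therefore constant. By Lemma 3 its value is $\operatorname{tr}f(H^\beta)$. In the limit,

$$\int f\,(dd^cG)^g=\int f\,d\mu .$$

Both measures are supported in the real compact set $\Sigma$, so they are equal. This proves Theorem 1. By result 3, it also proves the last assertion of Theorem 2.

## 5 Measure of the spectrum

### 5.1 A general criterion

The argument of this section does not depend on the particular model.

**Theorem 3.** *Let $H_k^\beta=\sum h_k(\mathbf n,\beta)U_{\mathbf n}\in\mathcal A_\beta$, $k=1,\dots,g$, be commuting self-adjoint elements for all real $\beta$ near an irrational $\eta$, with $|h_k|+|\partial_\beta h_k|\le Ce^{-c|\mathbf n|}$. Suppose that, along a sequence of reduced fractions $\beta$ with denominators $P\to\infty$ and $|\eta-\beta|\le P^{-2}$, there are smooth periodic maps $w^P:\mathbb R^{2g}\to\mathbb R^g$ such that:*

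- *(a) the joint eigenvalues of $\pi_\chi H^\beta$ lie in a finite set depending only on $P$ and $w^P(\chi)$;*
- *(b) $w^P\to w$ in $C^2$, where the components of $w$ are Poisson commuting trigonometric polynomials and $dw$ has rank $g$ somewhere;*
- *(c) the Fourier modes of $w$ span a space of dimension larger than $g$.*

*Then the density of states $\mu$ of $H=H^\eta$ is singular, and its joint spectrum $\Sigma$ has Lebesgue measure zero.*

Theorem 2 follows from Theorem 3, relation (3.4) and Section 3.3. For $g=1$ and $w=2\cos\chi_1+2\cos\chi_2$ one recovers the known theorem on the Harper operator.

Let $Y\subset\mathbb R^{2g}$ be the span of the kernels of $dw(\chi)$ at all points of rank $g$. Its orthogonal complement $I$ is the intersection of the row spaces of $dw(\chi)$ at these points. The row spaces are Lagrangian, so $I$ is isotropic. If $\dim I=g$, the row space would be constant and would contain all Fourier modes of $w$, contrary to (c). Thus

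$$d:=\dim I<g .\tag{5.1}$$

Define the derivations $D_yU_{\mathbf n}=i(y\cdot\mathbf n)U_{\mathbf n}$. The vector $v=D_yH\in\ell^2(\mathbb Z^{2g})^g$ is the velocity in the direction $y$. Let $m_y$ be its spectral measure on $\mathbb R^g\times\mathbb R^g$ for left and right multiplication by $H$. The restriction $m_y^0$ of $m_y$ to the diagonal is a measure on $\mathbb R^g$. It is the Drude weight resolved in the charges.

### 5.2 Vanishing of the Drude weight

**Lemma 4.** *For $y\in Y$ the measure $m_y^0$ is singular.*

*Proof.* The directions with this property form a linear space. So we may assume $y\in\ker dw(\chi_0)$, with $\chi_0$ a point of rank $g$.

Suppose $m_y^0$ is not singular. Project $v$ onto a part of the diagonal on which $m_y^0$ is nonzero and has bounded density, and normalize. This gives a unit vector $W$ that commutes with $H$, has $(W,v)=c_0>0$, and has a left spectral measure with bounded density.

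Truncate $W$ to $|\mathbf n|\le\sqrt P$. Let $b$ be the tuple of $P^g\times P^g$ matrices with the same coefficients in the representation $\pi_{\chi_0}$ of $\mathcal A_\beta$. Matrices carry the normalized Hilbert–Schmidt norm.

The implicit function theorem gives curves $\chi_P(r)$ through $\chi_0$ on which $w^P$ is constant, with $\chi_P'(0)\to y$ and bounded $\chi_P''(0)$. Put $\mathsf H(r)=\pi_{\chi_P(Pr)}H^\beta$. By (a) and continuity, the joint spectrum of $\mathsf H(r)$, with multiplicities, does not depend on $r$. Writing $\mathsf v=\mathsf H'(0)$, we have

$$\|\mathsf v\|\le C,\qquad\|\mathsf H''(0)\|\le CP,\qquad (b,\mathsf v)\to c_0 .\tag{5.2}$$

We work in a joint eigenbasis of $\mathsf H=\mathsf H(0)$, with levels $E_i\in\mathbb R^g$. The $b$-weight of a set of pairs $(i,j)$ is $P^{-g}\sum|b_{ij}|^2$, and similarly for $\mathsf v$. Fix $0<\delta<\frac14$.

*Step 1. For each fixed $T$, the pairs with $|E_i-E_j|\ge1/(TP)$ have $b$-weight $o(1)$.*

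Since $W$ commutes with $H$, Lemma B.1 gives

$$\|e^{i\xi\cdot\mathsf H}be^{-i\xi\cdot\mathsf H}-b\|_2\le C\varepsilon^2+o(1),\qquad|\xi|\le\varepsilon P .$$

For $|\xi|\le TP$ we divide the evolution into $\lceil T/\varepsilon\rceil$ such steps. The total error is $C(T+1)\varepsilon+o(1)$. As $\varepsilon$ is arbitrary, the error tends to zero uniformly in $|\xi|\le TP$. Averaging its square over this ball proves the claim.

*Step 2. Call $i$ crowded if more than $M$ levels lie within distance $1/P$ of $E_i$. For some $M$ independent of $P$, the crowded rows have $b$-weight at most $\delta$ for large $P$.*

Take a smooth $\phi$ supported in the unit ball of $\mathbb R^g$, with $\int|\phi|^2=1$. Put $\phi_\varepsilon(\xi)=(\varepsilon P)^{-g/2}\phi(\xi/\varepsilon P)$. Then $|\hat\phi_\varepsilon|^2$ is a probability density. At least half of its mass lies in a ball of radius $R/P$, where $R=R(\varepsilon)$.

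Let $\varrho$ be the left spectral measure of $b$ convolved with $|\hat\phi_\varepsilon|^2$. Its density at $E$ is $\|\hat\phi_\varepsilon(E-\mathsf H)b\|_2^2$. Apply Plancherel's theorem to $\xi\mapsto\phi_\varepsilon(\xi)e^{i\xi\cdot\mathsf H}b$ and compare with $W$ by Lemma B.1. For every Borel set $S$ this gives

$$\varrho(S)^{1/2}\le C|S|^{1/2}+C\varepsilon^2+o(1).$$

A maximal family of crowded levels with mutual distances above $2/P$ has at most $P^g/M$ members. Hence the $R/P$-neighbourhood $S$ of all crowded levels has volume at most $C(R+2)^g/M$. The weight of the crowded rows is at most $2\varrho(S)$. It suffices to choose $\varepsilon$ small and then $M$ large.

*Step 3. Clusters.*

Put $\rho_k=\delta^k/P$. Call $i$ isolated at scale $k$ if no level has distance from $E_i$ in $(\rho_{k+1},\rho_k]$. An uncrowded level fails to be isolated for at most $M$ values of $k$. So for some $k<L=\lceil M/\delta\rceil$ the rows that are not isolated have $b$-weight at most $2\delta$. Fix this $k$.

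The cluster of an isolated $i$ is $\{j:|E_j-E_i|\le\rho_{k+1}\}$. Two clusters are equal or disjoint. Each cluster has distance at least $\rho_k/2$ from all other levels.

*Step 4. The pairs lying in a common cluster have $\mathsf v$-weight at most $C\delta$.*

We use a sum rule of Thomas–Reiche–Kuhn type. Let $\Pi_E(r)$ be the spectral projections of the isospectral family, and let $X=\sum_E\Pi_E'\Pi_E$. Then $X^*=-X$ and

$$\mathsf H'=[X,\mathsf H],\qquad\mathsf H''=[X,[X,\mathsf H]]+[X',\mathsf H].$$

In particular $\mathsf v_{ij}=X_{ij}(E_j-E_i)$, which vanishes if $E_i=E_j$. For any $\mathbb R^g$-valued function $S$ on the spectrum it follows that

$$\sum_{E_i\ne E_j}|\mathsf v_{ij}|^2\,\frac{(S(E_i)-S(E_j))\cdot(E_i-E_j)}{|E_i-E_j|^2}=-\operatorname{Tr}S(\mathsf H)\cdot\mathsf H''(0).\tag{5.3}$$

On each cluster let $S(E)=E-E_i$, for one chosen isolated $i$ defining the cluster. Put $S=0$ elsewhere. Then $|S|\le\rho_{k+1}$.

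The fraction in (5.3) equals $1$ inside a cluster. For all other pairs its modulus is at most $4\delta$. By (5.2) the right hand side has modulus at most $CP^{g+1}\rho_{k+1}\le C\delta P^g$. This proves the claim.

*Conclusion.* Split the pairs in $(b,\mathsf v)$ into three classes.

- If $i$ is not isolated, the $b$-weight is at most $2\delta$ by Step 3.
- If $i$ is isolated and $j$ lies outside its cluster, then $|E_i-E_j|\ge\delta^L/P$. The $b$-weight is $o(1)$ by Step 1.
- The remaining pairs have $\mathsf v$-weight at most $C\delta$ by Step 4.

The Cauchy–Schwarz inequality gives $c_0\le C\sqrt\delta$, with $C$ independent of $\delta$. This is a contradiction. ∎

### 5.3 Singularity of the density of states

Fix a smooth $f$ supported in the unit ball of $\mathbb R^g$, with $0\le f\le1$ and $f(0)=1$. Put $a_{E,h}=f((H-E)/h)$.

Writing $f$ as a Fourier integral and using Duhamel's formula, we obtain

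$$\|D_ya_{E,h}\|_2^2\le\frac g{h^2}\int\Big|\int_0^1\nabla f\Big(\frac{rE'+(1-r)E''-E}h\Big)dr\Big|^2dm_y(E',E'').$$

The integral over $E$ of the squared modulus equals $h^g\psi((E'-E'')/h)$. By Plancherel's theorem $\psi$ is bounded and tends to zero along every ray. Therefore the function

$$\mathcal D_y(E,h)=h^{2-g}\|D_ya_{E,h}\|_2^2$$

has bounded integral over $E$. It is at most $Ch^{-g}m_y^0(B(E,h))$ plus a term that tends to zero in $L^1(dE)$ as $h\to0$. By Lemma 4 and Lebesgue differentiation, $\mathcal D_y(\cdot,h)\to0$ in measure for $y\in Y$.

Suppose now that $\mu$ has an absolutely continuous part. Take a set of positive measure on which its density is bounded above and away from zero. Lebesgue differentiation and Chebyshev's inequality give a constant $C_1\geq1$ and, for all small $h$, a point $E(h)$ such that $a=a_{E(h),h}$ satisfies

$$C_1^{-1}h^g\le\operatorname{tr}a^2\le\operatorname{tr}a\le C_1h^g,\qquad\sum_{y}\mathcal D_y\le C_1,\qquad\sum_{y\in Y}\mathcal D_y=o(1).\tag{5.4}$$

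The two sums run over orthonormal bases of $\mathbb R^{2g}$ and of $Y$.

Take $h=\gamma/P$ and $M=2C_1/\gamma$, with $0<\gamma<1$ fixed. Let $a'$ be the part of the Fourier series of $a$ supported in

$$\Omega=\{\mathbf n:\ \operatorname{dist}(\mathbf n,I)\le P/M,\ \ |\mathbf n|\le MP\}.\tag{5.5}$$

By (5.4),

$$\|a-a'\|_2^2\le h^g\Big(\frac{M^2}{\gamma^2}\,o(1)+\frac{C_1}{M^2\gamma^2}\Big)\le\frac12\|a\|_2^2$$

for large $P$. Hence $\|a'\|\operatorname{tr}a\ge\operatorname{tr}(aa')=\|a'\|_2^2\ge\frac12\operatorname{tr}a^2$, and so $\|a'\|\ge(2C_1^2)^{-1}$. On the other hand, Lemma B.2 gives

$$\|a'\|^2\le CM^dP^g\|a\|_2^2\le C'\gamma^{\,g-d},$$

with $C'$ independent of $\gamma$. By (5.1) this is a contradiction for small $\gamma$. Thus $\mu$ is singular.

Finally let $E\in\Sigma$, so that $a=a_{E,h}$ has norm $1$. Fix a Schwartz function $\phi$ on $\mathbb R^{2g}$ with integral $1$ and Fourier transform supported in the unit ball, and put

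$$a'=\int\phi(y)\,e^{D_y/P}a\,dy .$$

Then $a'$ has Fourier support in $|\mathbf n|\le P$, and $\|a'\|_2\le C\|a\|_2$. Since $\|D_ya\|\le C|y|/h$, we also have $\|a-a'\|\le C/(hP)$.

Choose $h=C_2/P$ with $C_2$ so large that $\|a'\|\ge\frac12$. Lemma B.2 with $I=0$ and $M=1$ gives

$$\mu\big(B(E,C_2/P)\big)\ge cP^{-g}.$$

So $\mu$ has positive upper density at every point of $\Sigma$. A singular measure has density zero almost everywhere, and therefore $|\Sigma|=0$. This completes the proofs of Theorems 3 and 2.

## 6 Summary

With unitary Weyl pairs and irrational anisotropy, the Baxter equation determines the spectrum of both deformed chains. The quantization condition is the coincidence of its two Lyapunov exponents on the two lines through the zeros of $\Delta$. The formula $\mu=(dd^cG)^g$ is a Thouless formula for $g$ commuting operators.

For $N\ge3$ the joint spectrum is a null set, and the joint spectral measures are singular in every representation. The reason is that the classical system governing the rational approximants depends on more than half of the angles.

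For $N=2$ this last condition fails, and we make no claim about the measure of the spectrum. We have not proved that $\Sigma$ is totally disconnected. Nor have we excluded eigenvectors in particular irreducible representations.

## Appendices

### A From the $\mathrm L$-operators to the transfer matrix

The elliptic $\mathrm L$-operator of [1, (4.1)] is

$$\theta_1(2z)^{-1}\,\mathrm M(z\mp u_2)\operatorname{diag}(e^{\eta\partial},e^{-\eta\partial})\,\mathrm N(z\mp u_1),$$

with $u_1+u_2=u-\eta$ and $u_1-u_2=a-\eta$. We use it without the additional factor $\sigma_3$ introduced there. By the bilinear theta relation, the entry $(\epsilon,\epsilon')$ of $\mathrm N(z\mp u_1)\mathrm M(z'\mp u_2)$ is

$$2\epsilon'\,\theta_1(\epsilon z+\epsilon'z'+u_1-u_2)\,\theta_1(\epsilon z-\epsilon'z'+u_1+u_2).$$

Moving the shifts to the right in the trace adds $\eta$ to both arguments and gives (2.1).

For the trigonometric $\mathrm L$-operator [1, (3.1)], the corresponding entry after moving the shifts is

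$$\epsilon\big(q^{\epsilon(u_1+1)}-(z'/z)\,q^{-\epsilon'u_2}\big).$$

Put $z=e^{2\pi ix}$ and take the spectral parameter of [1] equal to $u/2\eta$. Conjugation by $\prod z_n^\ell$ then gives (2.2) with $p=0$.

The sine-Gordon Lax matrix of [8], multiplied by $\sigma_1$, is proportional to this $\mathrm L$-operator with $q^{\ell+1/2}=e^{-\pi is}$ imaginary. Conjugation by $\sigma_1$ amounts to inverting the Weyl pair. For even $N$ the two transfer matrices therefore agree up to a constant, after inverting the pairs on every second site.

### B Two estimates on the quantum torus

Let $|\eta-\beta|\le P^{-2}$. The matrices $\pi_\chi(U_{\mathbf n})$ with $\mathbf n$ in the cube $(-P/2,P/2]^{2g}$ form an orthonormal basis of the matrix algebra. Let $J$ send $U_{\mathbf n}\in\mathcal A_\eta$ to $\pi_\chi(U_{\mathbf n})$ for $\mathbf n$ in this cube, and to $0$ otherwise. Then $J$ is a contraction for $\|\cdot\|_2$.

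**Lemma B.1.** *Under the assumptions of Theorem 3, let $\mathsf H=\pi_\chi H^\beta$. Let $b$ have Fourier support in $|\mathbf n|\le\sqrt P$, with $\|b\|_2\le1$. For small fixed $\varepsilon$ and $|\xi|,|\xi'|\le\varepsilon P$,*

$$\big\|e^{i\xi\cdot\mathsf H}(Jb)e^{i\xi'\cdot\mathsf H}-J\big(e^{i\xi\cdot H}be^{i\xi'\cdot H}\big)\big\|_2\le C\varepsilon^2+o(1),$$

*uniformly in $\xi$, $\xi'$ and $b$.*

*Proof.* Left and right multiplication by $H_k$ are bounded on $\ell^2$ with weight $e^{c|\mathbf n|/2}$. Hence $\psi(r)=e^{ir\xi\cdot H}be^{ir\xi'\cdot H}$, $0\le r\le1$, has weighted norm at most $e^{c\sqrt P/2+C\varepsilon P}$. Up to an exponentially small error it is supported in $|\mathbf n|\le C'\varepsilon P$. We take $\varepsilon\le1/(4C')$.

The structure constants of $\mathcal A_\eta$ and $\mathcal A_\beta$ differ by at most $C|\mathbf n||\mathbf n'|P^{-2}$. The coefficients of $H_k$ and $H_k^\beta$ differ by at most $CP^{-2}e^{-c|\mathbf n|}$. Therefore

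$$\|J(H_k\psi)-\mathsf H_kJ\psi\|_2\le CP^{-2}(1+\varepsilon P)$$

for large $P$, and the same holds for right multiplication. Duhamel's formula multiplies this bound by $O(\varepsilon P)$. ∎

**Lemma B.2.** *Let $I$ be an isotropic subspace of dimension $d$, and let $M\ge1$. If $a\in\mathcal A_\eta$ has Fourier support in the set (5.5), then*

$$\|a\|^2\le CM^dP^g\|a\|_2^2,$$

*with $C$ depending only on $g$.*

*Proof.* Let $a_\beta\in\mathcal A_\beta$ have the same coefficients as $a$. Each residue class modulo $P$ meets $\Omega$ in at most $CM^d$ points. By the Cauchy–Schwarz inequality, $\pi_\chi(a_\beta)$ has squared normalized Hilbert–Schmidt norm at most $CM^d\|a\|_2^2$. Its size is $P^g$, so

$$\|a_\beta\|^2\le CM^dP^g\|a\|_2^2 .$$

It remains to show that $\|a\|\le C\|a_\beta\|$. On $\ell^2(\mathbb Z^{2g})$ the operator $a$ has the matrix $a_{\mathbf n-\mathbf n'}e^{\pi i\eta\omega(\mathbf n,\mathbf n')}$. Tile $\mathbb R^{2g}$ by boxes with sides $MP$ along $I$ and $P/M$ across $I$. Only equal or adjacent boxes are coupled. So it suffices to bound the block between two such boxes.

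Choose a point $\mathbf n_0$ in one of them. Up to diagonal unitaries, the blocks of $a$ and $a_\beta$ differ by entrywise multiplication with

$$\exp\big(\pi i(\eta-\beta)\,\omega(\mathbf n-\mathbf n_0,\mathbf n'-\mathbf n_0)\big).$$

Use orthonormal coordinates adapted to $I$. Since $I$ is isotropic, no term of $\omega$ pairs two long directions. The exponent is therefore a sum of at most $4g^2$ products $f(\mathbf n)f'(\mathbf n')$ with $\sup|f|\sup|f'|\le C$. Expanding the exponential shows that this entrywise multiplication increases the operator norm by at most a constant factor. ∎
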